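# Triple collisions and the continuum limit of one-dimensional Riesz gases with inertia

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider identical particles on a circle which move with inertia, repel each other through a potential with singularity $|x|^{-a}$ in the mean-field scaling, and receive Brownian kicks of arbitrarily small fixed strength. For $a<1$ the potential is integrable, and the formal continuum approximation is the Vlasov–Fokker–Planck equation. We prove that this approximation is false for every $a\in(\frac12,1)$. Triple collisions keep the gas in local Maxwellian equilibrium, for all initial data of bounded energy and entropy. If the friction suppresses very large velocities, we identify the true limit as the compressible Euler–Riesz system, including its energy equation. The singularity is not regularised. The main step uses the Fisher information to follow, through a finite chain of scales, the vanishing fraction of triples that collide.

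## 1 Introduction

We study $n$ particles on $\mathbb T=\mathbb R/\mathbb Z$ with interaction energy
$$E_n(\mathbf x)=\frac1{n^2}\sum_{i<j}V(x_i-x_j)+\frac1n\sum_iU(x_i).\tag{1.1}$$
On the line, Kimura and van Meurs [1] show that the minimisers of such energies are close to the minimiser of the mean-field energy, for convex potentials with any integrable singularity $|x|^{-a}$. The mean-field description is also correct for the gradient flow, and for Newton's equations at zero temperature, as long as the limit is smooth [2]. We ask whether it survives when the particles have a spread of velocities. The equations of motion are
$$dx_i=v_i\,dt,\qquad dv_i=-n\,\partial_{x_i}E_n\,dt-R(v_i)\,dt+\sqrt{2\sigma}\,dB_i,\tag{1.2}$$
where the $B_i$ are independent Brownian motions.

**Assumption 1.1 ($V$, $U$, $R$ and $\sigma$).** Let $\frac12<a<1$ and $\sigma>0$. The potential $V$ is even and smooth on $\mathbb T\setminus\{0\}$, and $V(x)-|x|^{-a}$ is smooth near $0$. The potential $U$ is smooth. The friction $R$ is smooth, odd and non-decreasing, and for every $\delta>0$ it satisfies $R'(v)\le C_\delta+\delta vR(v)$.

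The choices $R=0$, $R=\gamma v$ and $R=\gamma\sinh v$ are allowed. The potential $V$ need not be convex or positive definite. After adding constants, $V\ge1$ and $U\ge0$.

Let $F_n(t)$ be the joint density of the particles, and set
$$\mu_n=\frac1n\sum_i\delta_{(x_i,v_i)},\qquad H_n=E_n+\frac1{2n}\sum_iv_i^2,\qquad \mathcal S_n=\frac1n\int F_n\log F_n .$$
Throughout the paper Assumption 1.1 holds, and the initial data satisfy
$$\sup_n\ \mathbb EH_n(0)<\infty,\qquad\sup_n\ \mathcal S_n(0)<\infty.\tag{1.3}$$
The formal limit of $\mu_n$ solves the Vlasov–Fokker–Planck equation
$$\partial_tf+v\partial_xf-\partial_x\big(V*\textstyle\int f\,dv+U\big)\,\partial_vf=\partial_v(\sigma\partial_vf+Rf).\tag{1.4}$$

### 1.1 Main results

A *Maxwellian* is a function $M_{\rho,u,\theta}(v)=\rho(2\pi\theta)^{-1/2}e^{-(v-u)^2/2\theta}$ with $\rho\ge0$ and $\theta>0$. A function of $(x,v)$ is a *local Maxwellian* if it is a Maxwellian for almost every $x$.

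Fix $T>0$. Choose $t\in[0,T]$ and $x\in\mathbb T$ uniformly and independently of the particles, and magnify the configuration around $x$:
$$\omega_n=\sum_i\delta_{(y_i,v_i(t))},\qquad y_i=n(x_i(t)-x)\in[-\tfrac n2,\tfrac n2).\tag{1.5}$$
Configurations are tested against bounded continuous functions supported in strips $[-L,L]\times\mathbb R$.

**Theorem 1.2 (Local equilibrium).** The laws of $\omega_n$ are tight. Every limit point is a mixture of Poisson processes with intensities $dy\,M_{\rho,u,\theta}(v)\,dv$.

**Theorem 1.3 (Failure of the mean-field limit).** Let $F_n(0)=f_0^{\otimes n}$, where $f_0$ is not a local Maxwellian. Then there are $\varphi\in C_b(\mathbb T\times\mathbb R)$ and $c,t_*>0$ such that
$$\liminf_{n\to\infty}\frac1{t_2-t_1}\int_{t_1}^{t_2}\Big(\mathbb E\int\varphi\,d\mu_n(t)-\int\varphi f_0\Big)dt\ge c\qquad\text{for all }0\le t_1<t_2\le t_* .$$
In particular, no subsequence of $\mathbb E\mu_n$ converges on any interval $[0,T]$ to a weakly continuous solution of (1.4) with datum $f_0$. If $R=\gamma v$ and $\gamma,\sigma\le1$, then $\varphi$, $c$ and $t_*$ do not depend on $\gamma$ and $\sigma$.

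The correct continuum model is the Euler–Riesz system. With $g=M_{\rho,u,\theta}$ it reads
$$\begin{aligned}
\partial_t\rho+\partial_x(\rho u)&=0,\\
\partial_t(\rho u)+\partial_x(\rho u^2+\rho\theta)&=-\rho\,\partial_x(V*\rho+U)-\textstyle\int Rg\,dv,\\
\partial_t\tfrac{\rho(u^2+\theta)}2+\partial_x\tfrac{\rho u(u^2+3\theta)}2&=-\rho u\,\partial_x(V*\rho+U)+\sigma\rho-\textstyle\int vRg\,dv .
\end{aligned}\tag{1.6}$$
We measure the distance to a probability density $g_t$ by the relative entropy
$$\mathcal H_n(t)=\frac1n\int F_n(t)\log\frac{F_n(t)}{g_t^{\otimes n}}.\tag{1.7}$$

**Theorem 1.4 (The Euler limit).** Let $\rho>0$, $u$ and $\theta>0$ be smooth on $[0,T]\times\mathbb T$ with $\int\rho=1$. Let $g=M_{\rho,u,\theta}$ and $F_n(0)=g_0^{\otimes n}$.

(i) Suppose that (1.6) holds, and that for some $c>0$
$$\sup_n\int_0^T\mathbb E\int e^{c|v|}\,d\mu_n\,dt<\infty.\tag{1.8}$$
Then $\mathcal H_n(t)\to0$ for every $t\le T$. Condition (1.8) is automatic if $R$ grows at least exponentially, for instance if $R=\gamma\sinh v$ with $\gamma>0$.

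(ii) Suppose that (1.6) holds without the terms containing $\sigma$ and $R$, and let $R(v)=\sigma v\exp((1+v^2)^{3/4})$ in (1.2). Then $\lim_{\sigma\to0}\limsup_{n\to\infty}\mathcal H_n(t)=0$ for every $t\le T$.

The mechanism is as follows. In the variables (1.5) the pair potential is $(\varepsilon/|y|)^a$ with $\varepsilon=n^{1-1/a}$. Two colliding particles merely swap velocities, whereas three particles within distance $\varepsilon$ acquire new ones. Heuristically, a particle takes part in $n\varepsilon=n^{2-1/a}$ such events per unit time, and this number diverges exactly when $a>\frac12$.

The difficulty is that only a fraction $\varepsilon$ of the neighbouring triples is on course for such an event. Weak convergence and entropy bounds do not see these triples, and no pointwise bound on the marginals is available. We proceed in four steps.

In Step 1 we show that $\omega_n$ converges along subsequences to a Poisson process with some random intensity $dy\,\mathbf f(v)\,dv$.

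In Step 2 we construct the scattering map of three isolated particles, and show by an explicit computation that it changes the velocities.

In Step 3, which is the core of the paper, we show that scattering cannot decrease suitable averages of $\mathbf f^{\otimes3}$. Triples at distance $\ell$ whose impact parameter lies in a window of width $b$ form a tube in phase space. The Fisher information in the velocities is bounded, and this forces the density in the tube to be independent of $b$ as long as $b\ll\ell^3$. The dynamics preserves the tube as long as $b\gg(\ell^3/n)^{1/2}+\varepsilon^a\ell^2$. Alternating these two facts, we reach $b=\varepsilon$ in finitely many steps when $n\varepsilon$ is a positive power of $n$. We then cross the collision and return to the original scale. This yields Theorems 1.2 and 1.3.

In Step 4 we insert Theorem 1.2 into a Gronwall estimate for the sum of $\mathcal H_n$ and a weighted version of the energy norm used in [1].

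### 1.2 Remarks on the theorems

**Role of the noise.** The noise acts on times of order one, and it is already present in (1.4). The instantaneous relaxation in Theorem 1.3 is caused by the Hamiltonian collisions. The noise enters the proof through the bound on the Fisher information.

**Range of validity.** Theorem 1.2 requires neither independent initial data nor a smooth macroscopic solution. It therefore also holds after shocks have formed.

**What is not proved.** We expect (1.4) to be correct for $a<\frac12$, but we do not prove this. We do not treat $\sigma=0$, and we obtain no rate in $n$. For linear friction, Theorems 1.2 and 1.3 are unconditional, while (1.8) remains a hypothesis in Theorem 1.4.

### 1.3 Position in the literature

**Kinetic mean-field limits.** In one dimension, (1.4) has been derived for the bounded Coulomb force [3]. In dimension $d\ge2$, singular forces with noise are treated in [4, 5, 6]. For suitably prepared data, [6] reaches all potentials $|x|^{-a}$ with $a<d-1$. For recent results without noise, see [7, 8]. All these works concern locally integrable forces. For more singular Riesz potentials the Vlasov equation is used as the formal limit; see, e.g., [9]. Theorem 1.3 shows that integrability of the potential does not justify it.

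**Euler limits.** Olla, Varadhan and Yau [10] derive the Euler equations with bounded velocities and a conservative noise which is fast on the macroscopic time scale. Deng, Hani and Ma [11] derive them for very dilute hard spheres in dimensions two and three, where binary collisions equilibrate the gas. Neither mechanism is present in (1.2). Hydrodynamic equations for one-dimensional Riesz gases are obtained formally in [12].

**Triple collisions.** Three-body relaxation in one dimension is well known in physics [13, 14], and the rate $n^{2-1/a}$ agrees with the scaling found in [13]. A ternary Boltzmann equation is derived in [15] for particles with a prescribed three-body collision law. We know of no earlier proof that triple collisions generated by a pair potential produce local equilibrium.

**Borrowed tools.** Lemma 3.1(iii) uses an interaction functional in the spirit of Bony [16]. The local energy in Lemma 4.2 follows Dobrushin and Fritz [17]. Lemma 4.3 is a variant of the classification of invariant states of the ideal gas [18, 19]. Lemma 5.2 adapts classical long-range scattering theory [20], and the function $D$ in Lemma 5.3 is the one in Calogero's integrability condition [21]. Fisher information is used to control singular interactions in [22]. Section 8 combines the relative entropy method [10] with the modulated energy [2], as is done in [23] for first-order systems.

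**Organisation of the paper.** Section 2 collects the notation and Section 3 the a priori estimates. Sections 4, 5 and 6 contain Steps 1, 2 and 3. The theorems are proved in Sections 7 and 8.

## 2 Notation

| Symbol | Meaning | Reference |
|---|---|---|
| $\mu(\varphi)$ | $\int\varphi\,d\mu$ | |
| $\langle y\rangle$ | $(1+y^2)^{1/2}$ | |
| $b\ll b'$ | $b/b'\to0$ as $n\to\infty$ | |
| $\lambda,\ \varepsilon$ | $\lambda=n^{a-1}=\varepsilon^a$ | (4.1) |
| $\xi_i,\ \mathcal I_n$ | $\xi_i=\partial_{v_i}\log F_n$ and $\mathcal I_n=\frac1n\sum_i\mathbb E\xi_i^2$ | Lemma 3.1 |
| $\eta(f,g)$ | $\int(f\log(f/g)-f+g)\,dv$ | Lemma 4.1 |
| $\omega,\ \mathbf f$ | microscopic limit and its velocity density | Section 4 |
| $Q$ | local energy | (4.2) |
| $Y,w,J$ | relative position, relative velocity and corrected angular momentum of a triple | Section 5 |

Constants $C,c>0$ are independent of $n$ and may change from line to line.

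## 3 A priori estimates

For $0<\delta\le\frac12$ let $p_i^\delta=\frac1n\sum_{j:\,0<|x_i-x_j|\le\delta}|x_i-x_j|^{-a}$.

**Lemma 3.1.** For every $T>0$ the following hold.

(i) $\sup_{t\le T}\mathbb EH_n+\int_0^T\mathbb E\mu_n(vR)\,dt\le C$.

(ii) $\mathcal S_n(t)+\sigma\int_0^t\mathcal I_n\le\mathcal S_n(0)+\int_0^t\mathbb E\mu_n(R')$. Consequently $\sup_{t\le T}|\mathcal S_n|+\int_0^T\mathcal I_n\le C$.

(iii) $\int_0^T\mathbb E\frac1n\sum_i(p_i^\delta)^2\,dt\le C\delta^{1-a}$.

*Proof.* By Itô's formula, $H_n$ has drift $\sigma-\mu_n(vR)$. This gives (i), global existence, and the fact that particles never meet.

Inequality (ii) is classical for smooth forces with bounded derivatives. In general, smooth $V$ near $0$ and continue $R$ linearly for large $|v|$. The modified process agrees with the original one with probability tending to one. By (i) and Assumption 1.1, the term $R'$ is uniformly integrable. Entropy and Fisher information are lower semicontinuous under a second moment bound, so (ii) passes to the limit. The moment bound also gives $\mathcal S_n\ge-C$.

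For (iii), let $\chi_i=\frac1n\sum_{j\ne i}(\frac12-\{x_i-x_j\})$, where $\{\cdot\}$ is the fractional part. Then $|\chi_i|\le1$ and $\dot\chi_i=\mu_n(v)-v_i$. If $j$ is the $m$-th right neighbour of $i$, at arc distance $r_{im}\le\frac12$, then $\chi_j-\chi_i=\frac mn-r_{im}$. The contribution of this pair to the drift of $\frac1n\sum_i\chi_iv_i$ is
$$-\frac1{n^2}V'(r_{im})\Big(\frac mn-r_{im}\Big)\ge\frac1{n^2}\Big(a\frac mn\,r_{im}^{-1-a}-Cr_{im}^{-a}\Big).$$
All other terms are controlled by (i). Hence
$$\int_0^T\mathbb E\frac1n\sum_ib_i\,dt\le C,\qquad b_i:=\frac1{n^2}\sum_{m:\,r_{im}\le1/2}m\,r_{im}^{-1-a}.$$
Since $b_i\ge\frac12(m/n)^2r_{im}^{-1-a}$, the fraction of particles within distance $r$ to the right of $x_i$ is at most $(2b_i)^{1/2}r^{(1+a)/2}$. Sum over dyadic $r\le\delta$, and argue in the same way on the left. ∎

## 4 The microscopic limit

The expected number of particles and the expected kinetic energy of $\omega_n$ in a strip are bounded. Hence $(t,x,\mu_n(t),\omega_n)$ is tight. We pass to a subsequence along which it converges in law to $(t,x,\mu,\omega)$. The limit law is invariant under translations of $\omega$, and $x$ is independent of $(t,\mu)$. By the ergodic theorem the random measure
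$$\mathbf f=\lim_{L\to\infty}L^{-1}\omega([0,L]\times\cdot\,)$$
exists, and $\mathbb E\mathbf f(1+v^2)<\infty$.

**Lemma 4.1 (Entropy).** (i) The number of points of $\omega_n$ in a strip is uniformly integrable. In every strip, the law of $\omega$ is absolutely continuous with respect to the Poisson law of intensity $dy\,M_{1,0,1}dv$.

(ii) The measure $\mathbf f$ has a density, and $\mu$ has the density $\mathbb E[\mathbf f(v)\mid t,x,\mu]$.

(iii) Let $g_t>0$ be probability densities such that $(t,x)\mapsto g_t(x,\cdot)\in L^1(\mathbb R)$ is continuous. Then
$$T\,\mathbb E\big[1_{t_1<t<t_2}\,\eta(\mathbf f,g_t(x,\cdot))\big]\le\liminf_n\int_{t_1}^{t_2}\mathcal H_n\,dt .$$

*Proof.* A Poisson process of intensity $ng_t$ has exactly $n$ points with probability at least $cn^{-1/2}$. So the unlabelled configuration has entropy at most $n\mathcal H_n+C\log n$ relative to this process. This entropy is superadditive over disjoint windows. Hence the restriction of $\omega_n$ to $[0,L]\times\mathbb R$ has, on average over $x$, relative entropy at most $(L+o(1))\mathcal H_n(t)+o(1)$. For $g=M_{1,0,1}$ this is bounded, which gives (i).

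Choose $\varphi_1=0,\varphi_2,\ldots\in C_b(\mathbb R)$ such that $\eta(f,g)=\sup_l\{f(\varphi_l)-g(e^{\varphi_l}-1)\}$ for all $f$ and $g$. Under the Poisson law, the variable
$$\Gamma=\max_{l\le m}\Big\{\omega_n(1_{[0,L]}\varphi_l)-L\int(e^{\varphi_l}-1)g_t(x,v)\,dv\Big\}$$
satisfies $\mathbb Ee^\Gamma\le m+o(1)$. By the entropy inequality, $\mathbb E[\Gamma\mid t]\le(L+o(1))\mathcal H_n(t)+\log m+o(1)$. Divide by $L$ and let $n$, $L$ and $m$ tend to infinity in this order. This proves (iii), and shows that $\mathbf f$ has a density.

Finally, let $\alpha\in C_c(\mathbb R)$ have integral one, and let $\Psi$ and $\varphi$ be bounded and uniformly continuous. Averaging over $x$ gives
$$\mathbb E\Big[\Psi(t,\mu_n)\sum_i\alpha(y_i)\varphi(x,v_i)\Big]=\mathbb E[\Psi(t,\mu_n)\mu_n(\varphi)]+o(1).$$
Pass to the limit using (i), and average over translations of $\alpha$. This proves (ii). ∎

We now keep the observation point $x$ fixed and measure time by $s$, in units of $1/n$. Then $dy_i=v_i\,ds$ and
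$$dv_i=-\sum_{j\ne i}V_n'(y_i-y_j)\,ds-\frac{U'(x_i)+R(v_i)}n\,ds+\sqrt{\frac{2\sigma}n}\,dB_i,\tag{4.1}$$
where $V_n(y)=V(y/n)/n$ satisfies $V_n'(y)=(\lambda|y|^{-a})'+O(n^{-2})$.

Let $\tilde V(y)=\lambda|y|^{-a}/(1+y^2/n)$. Then $|y\tilde V'|\le3\tilde V$ and $|V_n'-\tilde V'|\le Cn^{(a-3)/2}$. Replacing $V_n$ by $\tilde V$ therefore changes the total force on a particle by $o(1)$, uniformly over all configurations. With $\zeta(y)=\langle y\rangle^{-1-a}$, define
$$Q=\sum_i\zeta(y_i)e_i,\qquad e_i=1+\frac{v_i^2}2+\frac12\sum_{j\ne i}\tilde V(y_i-y_j).\tag{4.2}$$
A bound on $Q$ bounds the number of particles in every strip. It also gives
$$|v_i|\le(2Q)^{1/2}\langle y_i\rangle^{(1+a)/2},\qquad\sum_{j:\,|y_j-y|\ge d}|V_n'(y-y_j)|\le C_{d,L}\,\lambda Q\quad(|y|\le L).\tag{4.3}$$

**Lemma 4.2 (Local energy).** (i) $\mathbb EQ\le C$, and $Q$ converges in law, jointly with $\omega_n$, to $Q(\omega):=\omega(\zeta(y)(1+v^2/2))$. The convergence is locally uniform under shifts of the origin.

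(ii) There is $c>0$ such that for every $A\ge1$, uniformly over initial states with $Q\le A$,
$$\mathbb P\Big(\sup_{s\le cA^{-1/2}}Q(s)>2A\Big)\to0 .$$

*Proof.* The particles with $|y_i|>L$ contribute at most $CL^{-a}$ to $\mathbb EQ$. Moreover $\sum_j\tilde V(y_i-y_j)\le p_i^\delta+\delta^{-2-a}/n$. By Lemma 3.1(iii), the potential part of $Q$ tends to zero in mean. This gives (i).

Write $\zeta_i=\zeta(y_i)$. Since $vR(v)\ge0$, the drift of $Q$ is at most
$$\sum_i\zeta'(y_i)v_ie_i-\frac12\sum_{i<j}(\zeta_i-\zeta_j)\tilde V'(y_i-y_j)(v_i+v_j)+o(1)Q .$$
The first sum is at most $CQ^{3/2}$, by (4.3) and $|\zeta'|\le C\zeta/\langle y\rangle$. In the second sum, label each pair so that $|y_i|\le|y_j|$. If $|y_i-y_j|\le\langle y_j\rangle/2$, the term is bounded by $CQ^{1/2}\zeta_i\tilde V(y_i-y_j)$. Otherwise it is bounded by $C\lambda\zeta_i\zeta_j(|v_i|+|v_j|)$. So the drift is at most $CQ^{3/2}+C\lambda Q^2+o(1)Q$. The martingale part has quadratic variation at most $CQ\,ds/n$. Stop when $Q=2A$ to obtain (ii). ∎

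We use Mecke's theorem [24, Thm. 4.1]. It states that $\omega$ is Poisson with σ-finite intensity $m$ if and only if $\mathbb E\sum_{z\in\omega}\Psi(z,\omega-\delta_z)=\int\mathbb E\Psi(z,\omega)\,m(dz)$ for all measurable $\Psi\ge0$.

**Lemma 4.3.** Given $\mathbf f$, the process $\omega$ is Poisson with intensity $dy\,\mathbf f(v)\,dv$.

*Proof. Step 1: invariance under the free flow $\Phi_s(y,v)=(y+sv,v)$.* Fix $s_*>0$. The laws of $\omega_n(0)$ and $\omega_n(s_*)$ differ by $O(1/n)$ in total variation. So it suffices to show that $\omega_n(s_*)\to\Phi_{s_*}\omega$, and we may assume that $\omega_n(0)\to\omega$ almost surely. By Lemma 4.1(i), almost surely the free trajectories of $\omega$ have distinct velocities, no three of them meet, and no two meet at time $0$ or $s_*$.

Apply Lemma 4.2 on a time grid of mesh $cA^{-1/2}$. Outside an event of probability $CA^{-1/2}+o(1)$, we have $Q\le2A$ on $[0,s_*]$. The speeds in $|y|\le r$ are then at most $v_r=2A^{1/2}\langle r\rangle^{(1+a)/2}$. No particle enters the region $\{|y|<r-2v_rs\}$. Since $v_r=o(r)$, for large $r$ this region contains any given window up to time $s_*$. The boundedly many trajectories in it converge uniformly along subsequences, and their noise terms vanish. By (4.3), a limit trajectory is straight, and the velocities converge, while it stays away from the others.

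Suppose that exactly two limit trajectories meet with different velocities. Near that time the momentum and the energy of the pair, including its mutual potential, are conserved up to $o(1)$. Their distance $d$ satisfies
$$(d^2/2)''=\dot d^2+2a\lambda d^{-a}\ge c\tag{4.4}$$
up to an error whose time integral is $o(1)$. So they separate immediately, and the conservation laws show that they have exchanged velocities. Induction over the finitely many crossings proves that the unlabelled limit moves freely. Now let $A\to\infty$.

*Step 2: Mecke's identity.* Let $\varphi\in C_c^\infty(\mathbb R^2)$ and $G(\omega)=e^{-\omega(h)}$ with $0\le h\in C_c(\mathbb R^2)$. Integrate by parts in $v_i$ and average over $x$:
$$\Big|\mathbb E\sum_{z\in\omega_n}\partial_v(\varphi\circ\Phi_s)(z)\,G(\Phi_s(\omega_n-\delta_z))\Big|\le\sup_v\int|\varphi(y,v)|\,dy\ \ \mathbb E\frac1n\sum_i|\xi_i|\le C_\varphi .$$
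The constant does not depend on $s$. Let $n\to\infty$ and use Step 1:
$$\Big|\mathbb E\sum_{z\in\omega}(s\,\partial_y\varphi+\partial_v\varphi)(z)\,G(\omega-\delta_z)\Big|\le C_\varphi .$$
Letting $s\to\infty$, we find that $\mathbb E\sum_z\varphi(z)G(\omega-\delta_z)$ is unchanged when $\varphi$ is translated in $y$. This extends to all bounded measurable $G$.

Take $G=e^{-\omega(h)}\Psi(\mathbf f)$ and average over translations in $[L,2L]$. For large $L$ we have $G(\omega-\delta_z)=G(\omega)$ in every non-zero term. The ergodic theorem gives
$$\mathbb E\sum_{z\in\omega}\varphi(z)G(\omega-\delta_z)=\mathbb E\Big[G(\omega)\iint\varphi\,\mathbf f\,dy\,dv\Big].$$
This is Mecke's identity conditionally on $\mathbf f$. ∎

## 5 Scattering of three particles

Let $\mathbf 1=(1,1,1)$, let $\Pi$ be the plane orthogonal to $\mathbf 1$, and let $\mathcal C=\{Y\in\Pi:Y_1<Y_2<Y_3\}$. Three ordered particles have positions $Y\in\mathcal C$ relative to their centre, and velocities $\mathbf v=\bar v\mathbf 1+w$ with $w\in\Pi$. In isolation they satisfy
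$$\dot Y=w,\qquad\dot w=-\lambda\nabla W(Y),\qquad W(Y)=\sum_{k<l}|Y_k-Y_l|^{-a}.\tag{5.1}$$
In this section $\lambda=\varepsilon^a>0$ is arbitrary.

A state is *outgoing* (sign $+$) or *incoming* (sign $-$) if $\pm Y\cdot w>0$. Set $r=|Y|$, $\tau=r/|w|$ and $\hat w=\pm|w|Y/r\in\pm\mathcal C$. Let $\psi$ be the angle from $\hat w$ to $w$.

The torque $\Theta(Y)=Y\wedge\nabla W(Y)$ is not integrable along orbits. We therefore correct the angular momentum:
$$J=Y\wedge w+\frac{\lambda}{1-a}\,\frac{Y\cdot w}{|w|^2}\,\Theta(Y)=\pm r\Big(|w|\sin\psi+\frac{\lambda\Theta(Y)}{(1-a)|w|}\cos\psi\Big).\tag{5.2}$$
Dividing $Y$, $s$ and $J$ by $\varepsilon$ reduces (5.1) and (5.2) to the case $\lambda=1$.

Let $Y^\perp$ be the component of $Y$ orthogonal to $w$. Since $\Theta$ is homogeneous of degree $-a$,
$$w\cdot\nabla_Y\Big(\frac{Y\cdot w}{|w|^2}\Theta\Big)=(1-a)\Theta-Y^\perp\cdot\nabla\Theta .$$
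Hence, while $\hat w$ stays in a compact subset of $\pm\mathcal C$,
$$|\dot w|\le C\lambda r^{-1-a},\qquad|\dot J|\le C\lambda r^{-1-a}|J|+C\lambda^2r^{-2a}.\tag{5.3}$$

**Lemma 5.1 (Far field).** Let $K\subset\pm\mathcal C$ be compact, $M>0$ and $b\ge\varepsilon$, and let $L$ be large in terms of $K$ and $M$. Suppose that at some time $\hat w\in K$, $|J|\le Mb$ and $r\ge Lb$.

(i) Forwards and backwards in time, for as long as $r\ge Lb$, we have $|\psi|\le CL^{-a}$, and $w$ and $J/b$ vary by at most $C(\varepsilon/b)^aL^{1-2a}$.

(ii) Let $\lambda=n^{a-1}$, and add terms $O(\lambda)\,ds+O(n^{-1/2})\,dB$ to $dw$. Suppose that $\ell\le1$ and
$$\lambda\ell^2+(\ell^3/n)^{1/2}\ll b.\tag{5.4}$$
Then, with probability $1-o(1)$, the conclusions of (i) hold up to $o(1)$, forwards in time, for as long as $Lb\le r\le C\ell$.

*Proof.* Stop when $\hat w$ leaves a compact neighbourhood of $K$ or $|J|$ reaches $(M+1)b$. Until then, (5.2) gives $|\psi|\le CL^{-a}$, so $r$ is monotone with $|\dot r|\ge c$. Integrate (5.3) over $r\ge Lb$, using $2a>1$. This gives the stated bounds. Since $|\hat w-w|\le C|\psi|$, the stopping time is not reached for large $L$.

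In (ii) the time interval has length $O(\ell)$, and $|\nabla_wJ|+|\nabla_w^2J|\le C\ell$. By Itô's formula and Doob's inequality, the extra change of $J$ is of order $\lambda\ell^2+(\ell^3/n)^{1/2}$ in probability. The extra change of $w$ is $o(1)$. ∎

**Lemma 5.2 (The scattering map).** Let $\lambda=1$. On every orbit, $(w,J)$ has limits $(w^\pm,\beta^\pm)\in\pm\mathcal C\times\mathbb R$ as $s\to\pm\infty$. Each point of $\pm\mathcal C\times\mathbb R$ arises from exactly one orbit, up to a time shift. The map $\mathsf S(w^-,\beta^-)=(w^+,\beta^+)$ is a volume-preserving homeomorphism, and $|w^+|=|w^-|$.

*Proof. Limits.* The velocities $w_1$ and $w_3$ are monotone and bounded, so $w\to w^+$. Moreover
$$(r^2/2)''=|w|^2+aW\ge c,\tag{5.5}$$
so $r\ge cs$ for large $s$. Suppose that $w_1^+=w_2^+$. Then $d=Y_2-Y_1=o(s)$, and hence $\ddot d\ge ad^{-1-a}$ for large $s$. So $\dot d$ increases to zero, $d$ is bounded and $\ddot d\ge c$, which is impossible. The same applies to the other gap. Thus $w^+\in\mathcal C$, and $J$ converges by (5.3) and Gronwall's lemma. The limit $s\to-\infty$ is analogous. Conservation of energy gives $|w^+|=|w^-|$.

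*Uniqueness.* Let $\Delta$ be the difference of two orbits with the same outgoing data. Then $\dot\Delta\to0$ and $|\ddot\Delta|\le Cs^{-2-a}|\Delta|$. Successive integrations give $\Delta=O(s^{1-a})$, then $\dot\Delta=O(s^{-2a})$, then $\Delta\to\Delta_\infty$ and $\dot\Delta=O(s^{-1-a})$. The difference of the two values of $J$ tends to $\Delta_\infty\wedge w^+$, which therefore vanishes. After a time shift, $\Delta_\infty=0$. Then $\sup_{s\ge s_0}|\Delta|\le Cs_0^{-a}\sup_{s\ge s_0}|\Delta|$, so $\Delta=0$.

*Existence and continuity.* By Lemma 5.1(i) and continuous dependence on bounded time intervals, the asymptotic data depend continuously on the state. By the same lemma, the orbits with data in a compact set cross $\{r=L\}$ in a compact set of states. States with prescribed $(\hat w,J)$ and $r\to\infty$ lie on orbits whose data tend to the prescribed values. A limit of their crossing states has exactly these data. Together with uniqueness, this compactness also shows that $\mathsf S$ and $\mathsf S^{-1}$ are continuous.

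*Volume.* By Liouville's theorem, the map from the incoming to the outgoing crossing of $\{r=L\}$ preserves the flux measure $L|w|\cos\psi\,d\psi\,d\hat w$. By (5.2) this measure equals $(1+o(1))\,dJ\,d\hat w$ as $L\to\infty$. In the coordinates $(\hat w,J)$, the map and its inverse converge locally uniformly to $\mathsf S$ and $\mathsf S^{-1}$. ∎

The numbers $|w|$ and $P(w)=w_1w_2w_3$ determine $w\in\Pi$ up to a permutation.

**Lemma 5.3 (Scattering changes the velocities).** For every $w^-\in-\mathcal C$, the function $\beta^-\mapsto P(w^+)-P(w^-)$ takes both signs.

*Proof.* Let $V_a(y)=|y|^{-a}$, $V_{kl}=V_a(Y_k-Y_l)$ and $V_{kl}'=V_a'(Y_k-Y_l)$. Differentiating along (5.1) gives
$$\frac d{ds}\Big(P(w)-\lambda\sum_{\rm cyc}w_3V_{12}\Big)=\lambda^2D(Y),\qquad D=\sum_{\rm cyc}\big(V_{12}V_{31}'-V_{31}V_{12}'\big).$$
Thus $P(w^+)-P(w^-)=\lambda^2\int D\,ds$. The function $D$ is symmetric in the three particles. The coefficient of $V_{12}'$ in $D$ is $V_{23}-V_{31}$, which vanishes when $Y_1=Y_2$. Hence $|D|\le CWr^{-1-a}$.

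Take $\beta^-=\pm1/\varepsilon$ and rescale, so that the coupling is $\lambda=\varepsilon^a$ and $J\to\pm1$ as $s\to-\infty$. Let $\varepsilon\to0$. By Lemma 5.1(i) with $b=1$ and the binary collision argument of Lemma 4.3, the orbit converges, up to relabelling, to the straight line with velocity $w^-$ and $Y\wedge w^-=\pm1$. This line misses the origin.

Near a binary collision, (4.4) bounds the gap from below by $c|s-s_\varepsilon|$ for some $s_\varepsilon$. For large $|s|$, Lemma 5.1 gives $|D|\le C|s|^{-1-2a}$. So $D$ is uniformly integrable, and $\int D\,ds$ converges to the integral along the line.

Put $k_1=w_2^--w_3^-$ and cyclically. On the line, $Y_2-Y_3=k_1(s-s_1)$ and cyclically. Since $\sum k_i=\sum k_is_i=0$, we have $s_2-s_3=\gamma k_1$ and cyclically. Here $\gamma\ne0$, and it changes sign with $\beta^-$. Because $\frac12<a<1$,
$$\int V_{12}V_{31}\,ds=C_a|k_2k_3|^{-a}|s_2-s_3|^{1-2a},\qquad0<C_a<\infty .$$
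In the sense of principal values, $V_{31}'=-k_2^{-1}\partial_{s_2}V_{31}$ and $V_{12}'=-k_3^{-1}\partial_{s_3}V_{12}$. Applying $-k_2^{-1}\partial_{s_2}+k_3^{-1}\partial_{s_3}$ and summing cyclically, we obtain
$$\int D\,ds=C_a(1-2a)\,\frac{\operatorname{sgn}(\gamma)|\gamma|^{-2a}}{k_1k_2k_3\,|k_1k_2k_3|^a}\sum_{i=1}^3\operatorname{sgn}(k_i)|k_i|^{2-a}.$$
The $k_i$ are non-zero and sum to zero. The last sum therefore equals $\pm((p+q)^{2-a}-p^{2-a}-q^{2-a})$ for some $p,q>0$, and it does not vanish. The two signs of $\beta^-$ give opposite signs of the integral. ∎

## 6 Following triples through a collision

Fix a bounded Lipschitz function $h(y,v)\ge0$ with $h\ge1$ for $|y|\le2$ and $h=0$ for $|y|\ge L_0$. Set
$$G(\omega)=e^{-\omega(h)},\qquad\kappa(\mathbf v)=\sqrt3\ \mathbb E\big[G(\omega)\,\mathbf f(v_1)\mathbf f(v_2)\mathbf f(v_3)\big].$$
By Lemma 4.3, $\mathbb E[G\mid\mathbf f]\le e^{-c\mathbf f(1)}$, so $\kappa$ is integrable.

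**Proposition 6.1.** We have $\sqrt\kappa\in H^1(\mathbb R^3)$, and for almost every $(\bar v,w^-,\beta^-)$
$$\kappa(\bar v\mathbf 1+w^+)\ge\kappa(\bar v\mathbf 1+w^-).$$

We prove this after introducing good triples and tubes, and two lemmas about them.

**Good triples.** Let $I$ range over the triples of particles, listed from left to right, whose diameter is less than $1$ in the variables (1.5). Place the observation point at the centre of $I$. Let $\omega^I$ be the configuration of the other particles, and let $Q^I=Q-\sum_{i\in I}\zeta(y_i)(1+v_i^2/2)$.

For an integer $A\geq 1$, call $I$ *$A$-good* if $Q^I<A$, and if the origin and the positions of $\omega^I$ in $|y|\le L_0+2/A$ have mutual distances greater than $1/A$. This property does not involve the three velocities $\mathbf v_I$. Define the density $\kappa_{n,A}(Y,\mathbf v)$ by
$$\int\varphi\,\kappa_{n,A}=\frac1{nT}\int_0^{T+A/n}\mathbb E\sum_I1_{\{I\text{ is }A\text{-good}\}}\,G(\omega^I)\,\varphi(Y_I,\mathbf v_I)\,dt .$$
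It increases with $A$. Define $\kappa^*_{n,A}$ in the same way without the indicator.

If $m$ particles lie within distance $1$ of particle $i$, then $\sum_{I\ni i}G(\omega^I)\le m^2e^{3-m}\le C$. Integration by parts in $\mathbf v_I$, the Cauchy–Schwarz inequality and Lemma 3.1(ii) therefore give, for $n\ge A$,
$$\int\big|\nabla_{\mathbf v}\sqrt{\kappa_{n,A}}\big|^2\,dY\,d\mathbf v\le C\int_0^{T+1}\mathcal I_n\,dt\le C.\tag{6.1}$$
The same bound holds for $\kappa_{n,A}^*$.

To identify the limits, take $0\le\alpha\in C_c(\mathbb R)$ of integral one. Write $\frac1n\sum_I$ as the average over $x$ of $\sum_I\alpha(\text{centre of }I)$. The resulting functionals of $\omega_n$ are bounded, and goodness is an open condition. Lemma 4.2(i), Lemma 4.3 and three applications of Mecke's identity give
$$\kappa_{n,A}^*\to\kappa(\mathbf v)\ \text{ vaguely},\qquad\liminf_n\int_{\mathcal O}\kappa_{n,A}\ge\int_{\mathcal O}\kappa_A(\mathbf v)\quad\text{for open }\mathcal O.\tag{6.2}$$
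Here $\kappa_A$ is defined like $\kappa$, with the indicator that $\omega$ satisfies the goodness conditions. The factor $\sqrt3$ is the Jacobian of the centre variable. We have $\kappa_A\uparrow\kappa$. Lower semicontinuity in (6.1) shows that $\sqrt\kappa\in H^1$.

**Tubes.** Let $q=\bar v\mathbf 1+\hat w\in\Omega^\pm:=\mathbb R\mathbf 1\pm\mathcal C$. For an open set $O\Subset\Omega^\pm\times\mathbb R$, consider the tube
$$\mathcal T^\pm(\ell,b,O)=\{\pm Y\cdot w>0,\ \ \ell<\tau<2\ell,\ \ (q,J/b)\in O\}$$
and its normalised mass
$$m_A^\pm(\ell,b,O)=\frac1{\ell b}\int_{\mathcal T^\pm(\ell,b,O)}\kappa_{n,A}.$$
Below, $\ell$ and $b$ are sequences with $\varepsilon\le b\ll\ell\ll1$. By (5.2), in the tube we have $\psi=o(1)$ and $|\partial_\psi J|=(1+o(1))r|w|$. In polar coordinates,
$$dY\,d\mathbf v=r|w|\,d\psi\,d\tau\,dq=(1+o(1))\,dJ\,d\tau\,dq.\tag{6.3}$$

We say that $(\pm,\ell,b)$ *carries* a function $\phi(q,\beta)\ge0$ if
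$$\sup_A\ \liminf_{n\to\infty}\ m_A^\pm(\ell,b,O)\ge\int_O\phi\qquad\text{for every open }O\Subset\Omega^\pm\times\mathbb R .$$
It suffices to check this for rational boxes.

**Lemma 6.2 (Changing the width).** Let $b,b'\ll\ell^3$, and let $Z$ be a bounded open interval. If $(\pm,\ell,b)$ carries $\phi$, then $(\pm,\ell,b')$ carries the function $q\mapsto|Z|^{-1}\int_Z\phi(q,\beta)\,d\beta$.

*Proof.* Let $X\Subset\Omega^\pm$ be a box and $Z'$ a bounded open interval. Fixing $(q,\tau)$ fixes $Y$, $\bar v$ and $|w|$, so varying $\psi$ changes only the velocities. The conditions $J\in bZ$ and $J\in b'Z'$ define two intervals of angles $\psi$. Both lie in an interval of length $C\max(b,b')/\ell$.

Let $\bar\kappa$ and $\bar\kappa'$ be the averages of $\kappa_{n,A}$ over these two intervals. By the Cauchy–Schwarz inequality,
$$\big|\sqrt{\bar\kappa}-\sqrt{\bar\kappa'}\big|^2\le C\,\frac{\max(b,b')}\ell\int\big|\partial_\psi\sqrt{\kappa_{n,A}}\big|^2\,d\psi .$$
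Integrate against $\ell^{-1}d\tau\,dq$ over $(\ell,2\ell)\times X$. By (6.1) and (6.3), the right-hand side becomes at most $C\max(b,b')/\ell^3=o(1)$. Also by (6.3),
$$\frac{m_A^\pm(\ell,b,X\times Z)}{|Z|}=\frac{1+o(1)}\ell\int_X\int_\ell^{2\ell}\bar\kappa\,d\tau\,dq,$$
and likewise with primes. The triangle inequality in $L^2$ completes the proof. ∎

We extend $\mathsf S$ to a map $\Omega^-\times\mathbb R\to\Omega^+\times\mathbb R$ by keeping $\bar v$ fixed.

**Lemma 6.3 (Transport).** Let $b\ll\min(\ell,\ell')$ and $\max(\ell,\ell')\ll1$, and let (5.4) hold for both $\ell$ and $\ell'$.

(i) If $\ell'\ll\ell$ and $(-,\ell,b)$ carries $\phi$, then so does $(-,\ell',b)$.

(ii) If $\ell\ll\ell'$ and $(+,\ell,b)$ carries $\phi$, then so does $(+,\ell',b)$.

(iii) If $\ell'=\ell$, $b=\varepsilon$ and $(-,\ell,\varepsilon)$ carries $\phi$, then $(+,\ell,\varepsilon)$ carries $\phi\circ\mathsf S^{-1}$.

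*Proof.* Let the open set $O'$ define the target tube. Define the source tube by an open set $O\Subset O'$ in cases (i) and (ii), and $O\Subset\mathsf S^{-1}O'$ in case (iii). Start the full system from any state in which $I$ is $A$-good and lies in the source tube. The statements in Steps 1 and 2 concern times $s\le5\max(\ell,\ell')$. They hold with probability $1-o(1)$, uniformly in the starting state.

*Step 1: the other particles.* Initially $Q\le A+C_O$. By Lemma 4.2(ii), $Q$ stays bounded. By (4.3), the particles in a bounded window move by $o(1)$, and none arrives from far away. So the particles of $\omega^I$ which start in $|y|\le L_0+1/A$ stay at distance at least $1/(2A)$ from all other particles. They feel forces $O(\lambda)$, and their velocities change by $o(1)$.

Consequently $G(\omega^I)$ changes by a factor $1+o(1)$, and $I$ remains $A'$-good for some $A'\ge4A$ depending only on $A$ and $O$. Moreover $\bar v$ changes by $o(1)$, and $(Y,w)$ solves (5.1) with a perturbation as in Lemma 5.1(ii).

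*Step 2: the triple.* In cases (i) and (ii), apply Lemma 5.1(ii) with $L=c\min(\ell,\ell')/b\to\infty$. It shows that $(q,J/b)$ changes by $o(1)$, so the triple crosses the target tube.

In case (iii), fix a large $L$ and use Lemma 5.1(ii) until $r=L\varepsilon$. Consider the exact orbit through the state reached at that moment. By Lemma 5.1(i), its rescaled incoming data are within $CL^{1-2a}+o(1)$ of the initial value of $(q,J/\varepsilon)$. By (5.5), this orbit is outgoing with $r=2L\varepsilon$ after a time at most $C_L\varepsilon$. After rescaling by $\varepsilon$, this is a bounded time interval, on which the energy keeps the orbit away from $\partial\mathcal C$. The perturbed motion therefore follows it up to $o(1)$. Now apply Lemma 5.1 to the outgoing part. Since $\mathsf S$ is continuous, the triple crosses the target tube if $L$ is large enough in terms of $O$ and $O'$.

In all cases, Lemma 5.1(ii) shows that within each tube $|w|$ is constant up to $o(1)$ and $|\dot r|=(1+o(1))|w|$. So the triple spends a time at most $(1+o(1))\ell$ in the source tube, and at least $(1-o(1))\ell'$ in the target tube.

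*Step 3: counting.* Call a time *successful* for $I$ if $I$ is then $A$-good and in the source tube, and the events of Steps 1 and 2 follow. By the Markov property, the successful times account for a fraction $1-o(1)$ of the mass of the source tube.

Fix a path and a triple $I$. Take the first successful time, up to an arbitrarily small error. Follow the triple until it has crossed the target tube, and repeat from there. This covers the successful times by finitely many disjoint intervals. Steps 1 and 2 apply on each of them, and all of them end before the macroscopic time $T+A'/n$.

Sum over the intervals and over $I$, and take expectations. The normalised mass of the target tube at level $A'$ is then at least $1-o(1)$ times that of the source tube at level $A$. Finally let $O$ increase, and in case (iii) use that $\mathsf S$ preserves volume. ∎

*Proof of Proposition 6.1.* First fix a small $\ell$ and take $b=\ell^4$. As $n\to\infty$ we have $J\to Y\wedge w$, so (6.2) applies to the tubes. As $\ell\to0$ afterwards, $\mathbf v$ differs from $q$ by a rotation through a vanishing angle. By (6.3), the normalised tube integrals of $\kappa_A$ and $\kappa$ then tend to $\int_O\kappa_A(q)$ and $\int_O\kappa(q)$.

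A diagonal argument over $A$ and over rational boxes shows the following. If $\ell_0\to0$ slowly enough, then $(-,\ell_0,\ell_0^4)$ carries $\kappa$, and
$$\limsup_nm_A^+(\ell_0,\ell_0^4,O)\le\int_O\kappa\quad\text{for all $A$ and all rational boxes }O.\tag{6.4}$$

Choose an integer $N$ so large that $\delta=1/(N+2)$ satisfies
$$2\delta<\min\Big\{\frac{2a-1}{1-a},\ \frac16\Big\}.$$
This is possible because $a>\frac12$. We may assume that $\ell_0\ge\varepsilon^{\delta/4}$. Set
$$\ell_k=\varepsilon^{k\delta/3}\quad(1\le k\le N),\qquad b_k=\varepsilon^{(k+2)\delta}\quad(0\le k\le N).$$
Then $b_N=\varepsilon\ll\ell_N^3$, and $b_k\ll\ell_{k+1}^3\ll\ell_k^3$ for $k<N$. Since $1/n=\varepsilon^{a/(1-a)}$, condition (5.4) for $(\ell_k,b_k)$ follows from
$$\frac{k\delta}3+2\delta<\frac12<a,\qquad(k+4)\delta\le1+2\delta<\frac a{1-a}.$$

Alternating Lemmas 6.2 and 6.3(i), we find that $\kappa$ is carried by each of
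$$(-,\ell_0,\ell_0^4),\ \ (-,\ell_0,b_0),\ \ (-,\ell_1,b_0),\ \ (-,\ell_1,b_1),\ \ \ldots,\ \ (-,\ell_N,\varepsilon).$$
By Lemma 6.3(iii), $(+,\ell_N,\varepsilon)$ carries $\kappa\circ\mathsf S^{-1}$, where $\kappa$ is regarded as a function of $(q,\beta)$.

Fix an interval $Z$. Run through the same scales in reverse order, using Lemmas 6.2 and 6.3(ii). We find that $(+,\ell_0,\ell_0^4)$ carries $|Z|^{-1}\int_Z\kappa\circ\mathsf S^{-1}\,d\beta$. By (6.4), this function is at most $\kappa$ almost everywhere. Since $Z$ is arbitrary, $\kappa\circ\mathsf S^{-1}\le\kappa$ almost everywhere. As $\mathsf S$ preserves volume, this is the claim. ∎

## 7 Proofs of Theorems 1.2 and 1.3

*Proof of Theorem 1.2.* By Lemma 4.3 it remains to show that $\mathbf f$ is a Maxwellian.

Since $\sqrt\kappa\in H^1$, the function $\kappa$ is continuous on almost every circle on which $\bar v$ and $|w|$ are constant. It is symmetric, so on such a circle it is a continuous function of $P(w)$. By continuity of $\mathsf S$, on almost every circle Proposition 6.1 holds for all $(w^-,\beta^-)$.

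By Lemma 5.3, as $\beta^-$ varies, $P(w^+)$ covers a neighbourhood of $P(w^-)$. Thus every interior value of $P$ is a local minimum point of $\kappa$. A continuous function on an interval with this property is constant, because its set of maximisers on a compact subinterval is open and closed. Hence $\kappa$ is invariant under rotations about $\mathbf 1$, and in particular under $\mathsf R\mathbf v=2\bar v\mathbf 1-\mathbf v$.

Now take $h=h_0(y)-\log(1-\alpha(y)k(v))$. Here $h_0$ is fixed and admissible in Section 6, and $k\ge0$ is bounded and Lipschitz. The function $0\le\alpha\in C_c^\infty$ has integral one, vanishes on the support of $h_0$, and satisfies $\alpha k\le\frac12$. Then $\mathbb E[G\mid\mathbf f]=e^{-c\mathbf f(1)-\mathbf f(k)}$. Therefore, for every bounded $\varphi$,
$$\mathbb E\big[e^{-c\mathbf f(1)}e^{-\mathbf f(k)}\,\mathbf f^{\otimes3}(\varphi\circ\mathsf R-\varphi)\big]=0 .$$
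Laplace functionals determine finite measures. So $\mathbf f^{\otimes3}$ is almost surely invariant under $\mathsf R$.

If $\mathbf f\ne0$, let $X_1,X_2,X_3$ be independent with density $\mathbf f/\mathbf f(1)$. They have finite variance, and $X_1$ has the same law as $(2X_2+2X_3-X_1)/3$. Centre the variables and iterate this identity. The squares of the coefficients sum to one, and the largest coefficient tends to zero. By the central limit theorem, $X_1$ is Gaussian. ∎

*Proof of Theorem 1.3.* The Maxwellians, including $0$, form a closed subset $\mathcal M$ of $L^1(\mathbb R)$. Hence $d=\int_{\mathbb T}\operatorname{dist}(f_0(x,\cdot),\mathcal M)\,dx$ is positive. Let $\delta>0$ be small in terms of $d$. By the variational formula for entropy, there is a probability density $g=e^{-\varphi}$ such that $\varphi-|v|$ is bounded and continuous and $\int f_0\log(f_0/g)\le\delta$.

By Lemma 3.1 and Assumption 1.1, there is $t_*\le1$ such that $\mathcal S_n(t)\le\mathcal S_n(0)+\delta$ for $t\le t_*$. Then
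$$\mathcal H_n(t)\le2\delta+\mathbb E\mu_n(t)(\varphi)-f_0(\varphi).$$

Take $T=1$ and any convergent subsequence. By Theorem 1.2 and Pinsker's inequality, $\mathbb E[\|\mathbf f-g(x,\cdot)\|_1\mid t_1<t<t_2]\ge d-\sqrt{2\delta}$. Pinsker's inequality once more and Lemma 4.1 give
$$\tfrac12\big(d-\sqrt{2\delta}\big)^2\le\liminf_n\frac1{t_2-t_1}\int_{t_1}^{t_2}\mathcal H_n\,dt .$$
For small $\delta$ the two displays yield the claim for $\varphi$. The second moments are bounded, so $\varphi$ may be truncated at a large level. For $R=\gamma v$ with $\gamma,\sigma\le1$, all choices are uniform. ∎

## 8 Proof of Theorem 1.4

If $R$ grows at least exponentially, (1.8) follows from Lemma 3.1(i). We treat both parts of the theorem together. Put $\sigma'=0$ in part (i) and $\sigma'=\sigma\le1$ in part (ii). In part (ii), the constants in Lemma 3.1(i) and (iii), and those below, do not depend on $\sigma$.

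For $K\ge1+\|u\|_\infty$ let
$$m_K=\sup_n\int_0^T\mathbb E\mu_n(|v|^31_{|v|>K})\,dt,\qquad e(K)=m_K+m_K^{1/2}.$$
Then $e(K)\le Ce^{-cK}$ in part (i), and $e(K)\le C\sigma^{-1}\exp(-K^{3/2}/4)$ in part (ii).

*Step 1: the evolution inequality.* The Fourier coefficients of $V$ are asymptotic to $c|m|^{a-1}$. Adding a trigonometric polynomial, we obtain an even kernel $\bar V\ge V$ whose Fourier coefficients are comparable to $\langle m\rangle^{a-1}$. Then $\|\nu\|_*^2=\iint\bar V(x-x')\,d\nu\,d\nu$ defines a norm equivalent to that of $H^{-(1-a)/2}(\mathbb T)$. Set
$$\nu_n=\frac1n\sum_i\delta_{x_i}-\rho,\qquad j_n=\frac1n\sum_i(v_i-u(x_i))\delta_{x_i},\qquad k(x,x')=\frac{\bar V(x-x')}{\sqrt{\theta(x)\theta(x')}}.$$
All double integrals below exclude the diagonal. Let
$$\mathcal W_n=\frac12\iint k\,d\nu_n\,d\nu_n,\qquad\mathcal Y_n=\mathcal H_n+\mathbb E\mathcal W_n .$$
Then $\mathcal Y_n(0)=O(1/n)$.

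Completing a square gives $-\mathcal I_n\le\mathbb E\mu_n\big(2\partial_v^2\log g+(\partial_v\log g)^2\big)$. Combine this with Lemma 3.1(ii), Itô's formula for $\mu_n(\log g)$, and the identity $\partial_t\nu_n+\partial_x(u\nu_n+j_n)=0$. We obtain
$$\mathcal Y_n(t)\le o(1)+\int_0^t\mathbb E\Big[\mu_n(\Lambda)+\iint k_1\,d\nu_n\,d\nu_n+\iint k_2\,dj_n(x)\,d\nu_n(x')\Big],\tag{8.1}$$
where
$$\Lambda=\frac{-\partial_tg-v\partial_xg+\partial_x(V*\rho+U)\partial_vg+\partial_v(\sigma\partial_vg+Rg)}g,$$
$$k_1=\tfrac12\big(\partial_t+u(x)\partial_x+u(x')\partial_{x'}\big)k,\qquad k_2=\partial_xk-\frac{V'(x-x')}{\theta(x)} .$$
The leading singularities cancel. Indeed, $|k_2|\le C\bar V(x-x')$, and $k_1=c_1\bar V(x-x')+c_2$ with smooth functions $c_1(x,x')$ and $c_2(x,x')$.

Let $\Lambda_0=\Lambda$ in part (i). In part (ii), let $\Lambda_0$ be $\Lambda$ without the terms containing $\sigma$ and $R$. By Assumption 1.1,
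$$\Lambda\le\Lambda_0+C\sigma'(1+v^2),\qquad\Lambda_0\le C(1+|v|^3),\qquad|\Lambda_0|\le C e^{o(v^2)}.$$
The Euler equations state exactly that $\Lambda_0g$ is orthogonal to $1$, $v$ and $v^2$.

*Step 2: passing to the limit.* Take a subsequence as in Section 4. Write $\varrho=\int\mu\,dv$, $\nu=\varrho-\rho$ and $j=\int(v-u)\mu\,dv$, and define
$$\mathcal Y(t)=\mathbb E\big[\eta(\mathbf f,g_t(x,\cdot))+\|\nu\|_*^2\ \big|\ t\big].$$
Truncating $k$ from above shows that $\mathcal W_n$ is lower semicontinuous along convergent empirical measures, with limit functional $\frac12\|\nu/\sqrt\theta\|_*^2\ge c\|\nu\|_*^2$. Together with Lemma 4.1(iii), this gives
$$\liminf_n\mathbb E\mathcal W_n(t)\ge0\quad\text{for every }t,\qquad c\int_{t_1}^{t_2}\mathcal Y\le\liminf_n\int_{t_1}^{t_2}\mathcal Y_n.\tag{8.2}$$

By Lemma 3.1(iii) and the Cauchy–Schwarz inequality, the region $|x-x'|\le\delta$ contributes $O(\delta^{(1-a)/2})$ to the double integrals in (8.1). They therefore converge to their counterparts with $\nu$ and $j$. The same lemma gives
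$$\mathbb E\int(\bar V*\varrho)^2\varrho\,dx\le C.\tag{8.3}$$
The positive part of $\Lambda_0$ is uniformly integrable. So, in the upper limit, $\mathbb E\mu_n(\Lambda_0)$ may be replaced by $\mathbb E\mathbf f(\Lambda_0)$.

*Step 3: the local term.* For every Maxwellian $f$,
$$f(\Lambda_0)\le CK\,\eta(f,g)+Cf(|v|^31_{|v|>K}).\tag{8.4}$$
Suppose first that the parameters of $f$ are close to those of $g$. By orthogonality, $f(\Lambda_0)$ vanishes to second order in their difference, while $\eta(f,g)$ is comparable to its square. Otherwise $\eta(f,g)\ge c$, and the entropy inequality gives $f(1+v^2)\le C\eta(f,g)$. Then (8.4) follows from $\Lambda_0\le C(1+|v|^3)$.

By Theorem 1.2, (8.4) applies to $f=\mathbf f$.

*Step 4: the non-local terms.* Expand $c_1$ and $c_2$ in Fourier series. Multiplication by $e^{2\pi imx}$ has polynomially bounded norm on $H^{-(1-a)/2}$, so $|\iint k_1\,d\nu\,d\nu|\le C\|\nu\|_*^2$.

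Let $\bar\eta(x)=\eta(\mu(x,\cdot),g_t(x,\cdot))$. By Lemma 4.1(ii) and Jensen's inequality, $\bar\eta\le\mathbb E[\eta(\mathbf f,g)\mid t,x,\mu]$. Moreover
$$\bar\eta\ge\varrho\log\frac\varrho\rho-\varrho+\rho+\frac{j^2}{2\theta\varrho}.$$
In particular the negative part of $\nu$ satisfies $\nu_-^2\le C\bar\eta$. Since $|\nu|=\nu+2\nu_-$,
$$\big\|\bar V*|\nu|\big\|_{L^2}^2\le C\big\||\nu|\big\|_*^2\le C\|\nu\|_*^2+C\int\bar\eta .$$

Where $\varrho\le2\rho$ we have $j^2\le C\bar\eta$. Elsewhere $\varrho\le2|\nu|$, and
$$|j|\le4K|\nu|+2\varrho^{1/2}\Big(\int_{|v|>K}|v|^3\mu\,dv\Big)^{1/2}.$$
These bounds, (8.3) and the Cauchy–Schwarz inequality yield
$$\int_0^t\mathbb E\int|j|\ \bar V*|\nu|\,dx\le CK\int_0^t\mathcal Y+Ce(K).$$
This controls the term with $k_2$.

*Step 5: conclusion.* Collecting the estimates, we have for every $t\le T$
$$\limsup_n\mathcal Y_n(t)\le CK\int_0^t\mathcal Y+Ce(K)+C\sigma'.\tag{8.5}$$
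The functions $\mathcal Y_n$ are bounded above uniformly in $n$. By (8.2) and Fatou's lemma, $\mathcal Y(t)$ satisfies the same bound for almost every $t$. Gronwall's lemma gives
$$\mathcal Y(t)\le C\big(e(K)+\sigma'\big)e^{CKt}.$$

In part (i), let $K\to\infty$. Then $\mathcal Y=0$ on an interval of fixed length, and repeating the argument gives $\mathcal Y=0$ on $[0,T]$. By (8.5) and the first inequality in (8.2), $\mathcal H_n(t)\to0$ for every $t$.

In part (ii), take $K=(8\log(1/\sigma))^{2/3}$. Then $e(K)\le C\sigma$, and in the same way $\limsup_n\mathcal H_n(t)\le C\sigma e^{CKT}$. This tends to zero with $\sigma$.

The bounds do not depend on the subsequence, so they hold for the whole sequence. ∎
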